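\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Td}{\mathbb{T}^d}
\newcommand{\ep}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bj}{\mathbf{j}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

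\numberwithin{equation}{section}

\begin{document}

\title{Boundary Observability in All Bloch Bands\\ for Waves in Periodic Media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study second order wave systems with $\ep$-periodic coefficients in a bounded domain, at wavelengths comparable to the period, where the homogenized equation no longer describes the solutions. We prove that the modes whose eigenvalues satisfy $\ep^2\lambda\in J$ are observable from the boundary, uniformly in $\ep$, for every compact set $J$ that avoids an explicit set of exceptional energies. The exceptional set is discrete for smooth isotropic or planar scalar media in $C^{1,\gamma}$ domains, and for all symmetric elliptic systems with bounded measurable coefficients in almost every convex polytope. For convex domains and simple Bloch bands we determine the optimal observation time. We also obtain a Rellich estimate at these frequencies that requires no boundary condition.
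\end{abstract}

\section{Introduction}

This paper concerns Rellich estimates and boundary observability for waves in a periodic medium, when the wavelength may be as short as the period, or shorter by any fixed factor. Let $\Omega\subset\R^d$, $d\ge2$, be a bounded Lipschitz domain. We study the system
\begin{equation}\label{wave}
\rho(x/\ep)\,\partial_t^2u+\cL_\ep u=0\ \text{ in }\Omega\times\R,\qquad u=0\ \text{ on }\partial\Omega\times\R,
\end{equation}
where $u$ takes values in $\C^m$ and $\cL_\ep=-\dv(A(x/\ep)\nabla)$. The tensor $A=(a_{ij}^{\alpha\beta})$ and the scalar density $\rho$ are real, measurable and $\Z^d$-periodic. We assume throughout that, for some $\mu>0$,
\begin{equation}\label{assumptions}
a_{ij}^{\alpha\beta}=a_{ji}^{\beta\alpha},\qquad
\mu|\eta|^2\le a_{ij}^{\alpha\beta}\eta_i^\alpha\eta_j^\beta\le\mu^{-1}|\eta|^2\ \ (\eta\in\R^{dm}),\qquad
\mu\le\rho\le\mu^{-1}.
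\end{equation}

For a compact set $J\subset[0,\infty)$, let $\cH_\ep(J)$ be the span of the Dirichlet eigenfunctions, $\cL_\ep\phi=\lambda\rho(x/\ep)\phi$, with $\ep^2\lambda\in J$. We say that $J$ is \emph{uniformly observable in time $T$} if there are $C,\ep_0>0$ such that
\begin{equation}\label{obs}
E(u):=\int_\Omega\Big\{\rho(x/\ep)|\partial_tu|^2+A(x/\ep)\nabla u\cdot\overline{\nabla u}\Big\}dx
\le C\int_0^T\!\!\int_{\partial\Omega}\Big|\frac{\partial u}{\partial\nu_\ep}\Big|^2d\sigma\,dt
\end{equation}
for $0<\ep<\ep_0$ and all solutions of (\ref{wave}) with values in $\cH_\ep(J)$. Here $\partial u/\partial\nu_\ep$ is the conormal derivative. It belongs to $L^2$ when $A$ is H\"older continuous; if it is not in $L^2$, the right side is understood to be infinite.

The results are stated in terms of Bloch waves. Let $\Td=\R^d/\Z^d$ and $\nabla_\xi=\nabla+i\xi$, and put
\begin{equation}\label{fiber}
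P_\Lambda(\xi)=-\nabla_\xi\cdot A\nabla_\xi-\Lambda\rho:\ H^1(\Td)\to H^{-1}(\Td).
\end{equation}
Denote the kernel of this operator by $\cK(\xi,\Lambda)$. The \emph{Fermi surface} at the energy $\Lambda$ is $F_\Lambda=\{\xi\in\R^d:\cK(\xi,\Lambda)\ne0\}$. Define the current $j(\xi,V)\in\R^d$ by
\begin{equation}\label{current}
j_\ell(\xi,V)=\Im\int_{\Td}a_{\ell k}^{\alpha\beta}\,(\partial_k+i\xi_k)V^\beta\,\overline{V^\alpha}\,dy,
\end{equation}
and, for $\Lambda>0$, the compact convex set of \emph{group velocities}
\begin{equation}\label{velocities}
\cV(\xi,\Lambda)=\conv\Big\{\Lambda^{-1/2}j(\xi,V):\ V\in\cK(\xi,\Lambda),\ \int_{\Td}\rho|V|^2=1\Big\}.
\end{equation}
On a simple band $\Lambda=\omega(\xi)^2$ this set is the single vector $\nabla\omega(\xi)$. With $\mathcal D=\conv(\overline\Omega-\overline\Omega)$ and $J\subset(0,\infty)$, let
\begin{equation}\label{Tstar}
T_*(J)=\sup\big\{t>0:\ t\,\cV(\xi,\Lambda)\cap\mathcal D\ne\emptyset\ \text{ for some }\Lambda\in J,\ \xi\in F_\Lambda\big\},
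\end{equation}
where $\sup\emptyset=0$. If $\Omega$ is convex, $T_*(J)$ is the longest time needed to cross $\Omega$ at one of these velocities.

We call $\Omega$ \emph{admissible} if $\Omega=\{\psi_1>0,\dots,\psi_N>0\}$, where $\psi_i\in C^{1,\gamma}_{loc}(\R^d)$ for some $\gamma\in(0,1]$ and $\nabla\psi_i\ne0$ on $\Gamma_i=\overline\Omega\cap\{\psi_i=0\}$. The vectors $\nabla\psi_i(x)$, $x\in\Gamma_i$, are called the normals of $\Omega$. Bounded $C^{1,\gamma}$ domains are admissible. So are convex polytopes, with one affine $\psi_i$ for each facet. The set of \emph{exceptional energies} is $\cE=\cT\cup\cR$, where
\begin{equation}\label{exceptional}
\begin{aligned}
\cT&=\{\Lambda>0:\ 0\in\cV(\xi,\Lambda)\text{ for some }\xi\},\\
\cR&=\{\Lambda\ge0:\ F_\Lambda\text{ contains a line parallel to a normal of }\Omega\}.
\end{aligned}
\end{equation}
We prove four theorems.

\begin{thm}\label{main}
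Let $\Omega$ be admissible and let $J$ be a compact subset of $[0,\infty)\setminus\cE$. Then $J$ is uniformly observable in every sufficiently large time. If $0\notin J$, then $T_*(J)<\infty$ and $J$ is uniformly observable in every time $T>T_*(J)$.
\end{thm}

\begin{thm}\label{discrete}
Let $\Omega$ be admissible. Then $\cT\cap[0,K]$ is finite for every $K$, the set $\cE$ is closed, and $\inf\cE=\inf\cT>0$. Moreover, $\cE=\cT$ in each of the following cases:
\begin{enumerate}
\item[\rm(a)] $m=1$ and $A=a(y)I$ with $a\in W^{2,\infty}(\Td)$;
\item[\rm(b)] $m=1$, $d=2$ and $A$ is smooth;
\item[\rm(c)] $\Omega$ is a convex polytope, and the normal to each facet has rationally independent coordinates.
\end{enumerate}
\end{thm}

No regularity of $\rho$ is assumed in any of these cases, and in (c) the system is arbitrary. Thus, however large $K$ is, the spectrum below $K\ep^{-2}$ becomes uniformly observable once arbitrarily small neighborhoods of finitely many values of $\ep^2\lambda$ are removed. The next theorem shows that in general some values must be removed, and that the time $T_*(J)$ cannot be improved.

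\begin{thm}\label{sharp}
Suppose that $A$ is H\"older continuous. Let $\Lambda>0$ be an interior point of $J$. Assume that $\dim\cK(\xi_0,\Lambda)=1$ and write $\cV(\xi_0,\Lambda)=\{\bv\}$. If $\Omega$ contains a segment $[x_0,x_0+T\bv]$, then $J$ is not uniformly observable in time $T$. In particular, if $\bv=0$, it is not uniformly observable in any time.

Suppose further that $\Omega$ is convex and admissible, that $J\subset(0,\infty)\setminus\cE$ is a compact interval of positive length, and that $\dim\cK(\xi,\Lambda)\le1$ for all $\xi$ and all $\Lambda\in J$. Then $J$ is uniformly observable for $T>T_*(J)$ and is not for $T<T_*(J)$.
\end{thm}

The last theorem is a Rellich estimate, in which no boundary condition is imposed.

\begin{thm}\label{cauchy}
Let $\Omega$ and $J$ be as in Theorem \ref{main}. There are $C,\ep_0>0$ with the following property. If $\ep<\ep_0$, $\omega\ge0$, $\ep^2\omega^2\in J$, and $u\in H^1(\Omega)$ satisfies $\cL_\ep u-\omega^2\rho(x/\ep)u=f\in L^2(\Omega)$, then
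\begin{equation}\label{cauchy-est}
\|\nabla u\|_{L^2(\Omega)}+\omega\|u\|_{L^2(\Omega)}
\le C\Big\{\|f\|_{L^2(\Omega)}+\Big\|\frac{\partial u}{\partial\nu_\ep}\Big\|_{L^2(\partial\Omega)}+\ep^{-1}\|u\|_{L^2(\partial\Omega)}\Big\}.
\end{equation}
\end{thm}

We comment on earlier work and on the scope of these results.

\begin{remark}\label{history}
The problem of controlling (\ref{wave}) uniformly in $\ep$ goes back to J.-L.~Lions \cite{Lions}. Avellaneda, Bardos and Rauch \cite{ABR} showed that (\ref{obs}) fails without a restriction on the frequencies. The one-dimensional problem was then analyzed by Castro and Zuazua \cite{Castro,CZ1,CZ2}, who identified $\lambda\approx\ep^{-2}$ as the critical scale.

In higher dimensions, Kenig and Shen \cite{KS1,KS2} proved uniform Rellich estimates at frequency zero in Lipschitz domains. Kenig, Lin and Shen \cite{KLS} bounded the conormal derivatives of eigenfunctions with $\lambda\le c\ep^{-1}$. Under smoothness assumptions, uniform boundary observability was obtained for $\lambda\le c\ep^{-1/2}$ by Lin and Shen \cite{LS} (this is the range after their erratum; see \cite{HZ}), up to the scale $\ep^{-1}$ by Geng, Wang and Wang \cite{GWW}, and up to the scale $\ep^{-4/3}$ by Huang and Zhuge \cite{HZ}. For interior observation and an oscillating density, Lebeau \cite{Lebeau} reached $\lambda\le c\ep^{-2}$ with $c$ small.

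In all of these higher-dimensional results $\ep^2\lambda$ is small, so only the bottom of the Bloch spectrum is involved. Theorems \ref{main} and \ref{discrete} allow $J=[0,K]$ for every $K<\inf\cT$, in every medium and every admissible domain. Their main content, however, lies in the rest of the spectrum, where there is no homogenized operator to compare with and where bands may overlap and cross.
\end{remark}

\begin{remark}\label{applications}
Let $A$ be H\"older continuous. By the duality argument of \cite{Lions}, (\ref{obs}) yields uniform controllability. Given initial data $(y_0,y_1)$, there is a Dirichlet control $h$ with
$$
\|h\|_{L^2(\partial\Omega\times(0,T))}\le C\big\{\|y_0\|_{L^2(\Omega)}+\|\rho(x/\ep)y_1\|_{H^{-1}(\Omega)}\big\}
$$
such that the spectral projection of the state at time $T$ onto $\cH_\ep(J)$ vanishes.

Theorem \ref{cauchy} applies to the impedance condition $\partial u/\partial\nu_\ep-i\omega u=h$. The imaginary part of Green's identity gives $\omega^2\|u\|^2_{L^2(\partial\Omega)}\le2\omega\|u\|_{L^2(\Omega)}\|f\|_{L^2(\Omega)}+\|h\|^2_{L^2(\partial\Omega)}$. Hence, if $0\notin J$, the left side of (\ref{cauchy-est}) is at most $C\{\|f\|_{L^2(\Omega)}+\|h\|_{L^2(\partial\Omega)}\}$, as in a homogeneous medium.
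\end{remark}

\begin{remark}\label{scope}
If $\xi\in\pi\Z^d$ and $\cK(\xi,\Lambda)$ is spanned by one function $V$, then $e^{i\xi\cdot y}V$ may be chosen real, and $j(\xi,V)=0$. So every positive simple periodic or antiperiodic eigenvalue is an obstruction of the kind described in Theorem \ref{sharp}. Where bands cross, our condition is sufficient but need not be necessary; for instance, $\pi^2\in\cT$ when $A=I$ and $\rho=1$.

We do not know whether Theorem \ref{main} holds in all Lipschitz domains, or whether the set $\cR$ can be omitted in general. The inequality opposite to (\ref{obs}) is false at the critical scale even for $d=1$, because eigenfunctions may concentrate at the boundary (see \cite{CZ1,CZ2,KLS}).
\end{remark}

\begin{remark}\label{rescaling}
We shall rescale so that the period is one. Put $R=\ep^{-1}\ge1$, $\Omega_R=R\Omega$, $\cL=\cL_1$ and $P_\Lambda=\cL-\Lambda\rho$. Then (\ref{obs}) keeps its form, with $\Omega_R$ and $RT$ in place of $\Omega$ and $T$. The space $\cH_\ep(J)$ becomes the span $\cH(J)$ of the eigenfunctions in $\Omega_R$ with eigenvalues in $J$. Estimate (\ref{cauchy-est}) becomes
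\begin{equation}\label{cauchy-R}
\int_{\Omega_R}\big(|\nabla u|^2+\Lambda|u|^2\big)\le CR^2\int_{\Omega_R}|P_\Lambda u|^2+CR\int_{\partial\Omega_R}\Big(\Big|\frac{\partial u}{\partial\nu}\Big|^2+|u|^2\Big),\qquad\Lambda\in J.
\end{equation}
\end{remark}

The starting point of the proof is the idea of Kenig and Shen \cite{KS1,KS2} that, in a periodic medium, the derivative in the Rellich multiplier should be replaced by a difference of lattice translates. We use general finite combinations of translates, chosen according to the group velocities. The resulting multiplier is a conjugate operator in the sense of Mourre \cite{Mourre}. For periodic operators in the whole space, such operators were constructed outside a discrete set of energies by G\'erard and Nier \cite{GN}. Sections 2 and 3 contain the elementary version of that theory which we need.

The difficulty is at the boundary. The multiplier is not local, so the boundary term is not the square of the conormal derivative. It is the product of the conormal derivative and the values of $u$ several periods away. Unique continuation from Cauchy data, when it is available at all, bounds these values only with a H\"older exponent, and this would cost a power of $R$. In Section 4 we prove a \emph{linear} bound for the energy in a boundary layer of any fixed width. In a half-space it follows from the analyticity of the Bloch transform along the normal direction, by a periodic version of the division argument of Malgrange and Ehrenpreis (see \cite[\S7.3]{Hormander}). This is the only place where $\cR$ enters. A curved boundary is flat, up to a bounded error, on balls whose radius is a power of $R$, and the errors from localizing to such balls can be iterated away. Section 5 derives the Rellich estimates. Section 6 obtains the time $T_*$ from a conservation law, and Section 7 completes the proofs.

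We close the introduction with some notation. Constants never depend on $R$. Functions in $H^1_0(\Omega_R)$ and $L^2(\Omega_R)$ are extended by zero. Norms with no domain indicated are taken over $\R^d$, and $\|\cdot\|$ is the $L^2$ norm. We write $\fa(v,w)=\int A\nabla v\cdot\overline{\nabla w}$, and $\langle\cdot,\cdot\rangle$ is the sesquilinear pairing of $H^{-1}$ and $H^1$. Let
$$
\Sigma_M=\{x\in\R^d:\dist(x,\partial\Omega_R)<M\}.
$$
If $G\in H^{-1}$ is supported in $\overline{\Sigma_1}$, a cutoff function shows that
\begin{equation}\label{locality}
|\langle G,\varphi\rangle|\le C\|G\|_{H^{-1}}\|\varphi\|_{H^1(\Sigma_2)}.
\end{equation}
If $v\in H^1_0(\Omega_R)$ and $P_\Lambda v=f\in L^2$ in $\Omega_R$, then in $\R^d$ we have
\begin{equation}\label{jump}
P_\Lambda v=f+G,\qquad G=\frac{\partial v}{\partial\nu}\,d\sigma,\qquad
\|G\|_{H^{-1}}\le C\Big\|\frac{\partial v}{\partial\nu}\Big\|_{L^2(\partial\Omega_R)},
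\end{equation}
by the definition of the conormal derivative and the trace inequality. Poincar\'e's inequality reads $\|v\|\le CR\|\nabla v\|$. Repeated indices are summed.

\section{Bloch waves and group velocities}

We first recall some standard facts; see \cite{Kuchment,Kato}. The Bloch transform of a compactly supported function $v$ is
$$
\widehat v(\xi)(y)=\sum_{k\in\Z^d}v(y+k)e^{-i\xi\cdot(y+k)},\qquad y\in\Td.
$$
It commutes with multiplication by periodic functions, and it turns $\nabla$ into $\nabla_\xi$ and $P_\Lambda$ into $P_\Lambda(\xi)$. For real $\xi$ put $\|V\|_{1,\xi}^2=\int_{\Td}(|\nabla_\xi V|^2+|V|^2)$, and let $\|\cdot\|_{-1,\xi}$ be the dual norm. Give $Q=[-\pi,\pi]^d$ its normalized Lebesgue measure. The transform extends to a unitary map from $L^2(\R^d)$ onto $L^2(Q\times\Td)$, and
\begin{equation}\label{parseval}
\|v\|_{H^{\pm1}}^2=\int_Q\|\widehat v(\xi)\|_{\pm1,\xi}^2\,d\xi,\qquad
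\int_{\R^d}\bj(v)\,dx=\int_Qj(\xi,\widehat v(\xi))\,d\xi,
\end{equation}
where $\bj_\ell(v)=\Im\big(a_{\ell k}^{\alpha\beta}\partial_kv^\beta\,\overline{v^\alpha}\big)$. Multiplication by $e^{-2\pi ik\cdot y}$ identifies all objects at $\xi$ with those at $\xi+2\pi k$.

If $b(\xi)$ is real, continuous and $2\pi\Z^d$-periodic, let $b(D)$ be the operator that multiplies $\widehat v(\xi)$ by $b(\xi)$. It is self-adjoint, it commutes with $\nabla$, $A$ and $\rho$, and its norm on $L^2$ and on $H^{\pm1}$ is at most $\sup|b|$. For a trigonometric polynomial $b=\sum b_ke^{ik\cdot\xi}$ we have $b(D)v=\sum b_kv(\cdot+k)$.

The operator $P_\Lambda(\zeta)$ is a polynomial in $\zeta\in\C^d$ and a compact perturbation of an isomorphism. By the analytic Fredholm theorem,
\begin{equation}\label{fredholm}
\begin{gathered}
\text{if $P_\Lambda(\xi+zp)$ is injective for one $z\in\C$,}\\
\text{then it is invertible for all $z$ outside a discrete subset of $\C$.}
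\end{gathered}
\end{equation}
Also, $\{(\xi,\Lambda):\xi\in F_\Lambda\}$ is closed. Since it is periodic in $\xi$,
\begin{equation}\label{closed}
\{(p,\Lambda):\ \xi+\R p\subset F_\Lambda\text{ for some }\xi\}\ \text{ is closed in }\R^d\times[0,\infty).
\end{equation}

Suppose that $\dim\cK(\xi_0,\Lambda_0)=r\ge1$. The Riesz projection of $\rho^{-1}P_0(\xi)$ around $\Lambda_0$ and the Gram--Schmidt process give isometries $U(\xi):\C^r\to L^2(\Td,\rho\,dy)$, with values in $H^1(\Td)$, and Hermitian $r\times r$ matrices $H(\xi)$. Both are real analytic near $\xi_0$, and
$$
\cK(\xi,\Lambda)=U(\xi)\ker(H(\xi)-\Lambda)\qquad\text{for $(\xi,\Lambda)$ near $(\xi_0,\Lambda_0)$}.
$$
For fixed $V$, the gradient in $\xi$ of $\langle P_0(\xi)V,V\rangle$ is $2j(\xi,V)$. Differentiating $c^*Hc=\langle P_0Uc,Uc\rangle$ and using that $U$ is isometric, we find
\begin{equation}\label{feynman}
c^*\nabla H(\xi)c=2j(\xi,U(\xi)c)\qquad\text{if $c$ is an eigenvector of $H(\xi)$}.
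\end{equation}

\begin{lemma}\label{local-positivity}
Let $\Lambda_0>0$ and $\xi_0,\be\in\R^d$. Suppose that $\be\cdot\bv>1$ for every $\bv$ in the possibly empty set $\cV(\xi_0,\Lambda_0)$. Then there are $c,C>0$ such that, for $(\xi,\Lambda)$ near $(\xi_0,\Lambda_0)$ and all $V\in H^1(\Td)$,
\begin{equation}\label{positivity}
\be\cdot j(\xi,V)-\sqrt\Lambda\int_{\Td}\rho|V|^2\ge c\|V\|_{1,\xi}^2-C\|P_\Lambda(\xi)V\|_{-1,\xi}^2 .
\end{equation}
In particular, $\be\cdot\bv\ge1$ on $\cV(\xi,\Lambda)$ for such $(\xi,\Lambda)$.
\end{lemma}

\begin{proof}
At $(\xi_0,\Lambda_0)$ the left side is a bounded Hermitian form on $H^1(\Td)$. It is positive definite on the finite-dimensional space $\cK(\xi_0,\Lambda_0)$. Write $V=V'+V''$, with $V'$ in this space and $V''$ orthogonal to it. The Fredholm property gives $\|V''\|_{1,\xi_0}\le C\|P_{\Lambda_0}(\xi_0)V\|_{-1,\xi_0}$, and (\ref{positivity}) at $(\xi_0,\Lambda_0)$ follows from the Cauchy inequality. All the forms in (\ref{positivity}) depend continuously in norm on $(\xi,\Lambda)$, so the inequality persists nearby with $c/2$ in place of $c$.
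\end{proof}

If $\Lambda_0\in(0,\infty)\setminus\cT$, then a vector $\be$ as in the lemma exists for every $\xi_0$, because $0$ can be separated from $\cV(\xi_0,\Lambda_0)$. By compactness, the group velocities with energies in a compact set $J\subset(0,\infty)\setminus\cT$ are bounded away from zero. Hence $T_*(J)<\infty$ for such $J$.

\begin{lemma}\label{mourre}
Let $\Lambda_0\in[0,\infty)\setminus\cT$ and put $N(v)^2=\|\nabla v\|^2+\Lambda_0\|v\|^2$. There is a trigonometric polynomial $b:\R^d\to\R^d$ such that $\|b(D)v\|\le CN(v)$ and
\begin{equation}\label{mourre-est}
cN(v)^2\le\int_Qb(\xi)\cdot j(\xi,\widehat v(\xi))\,d\xi+C\|P_\Lambda v\|_{H^{-1}}^2
\end{equation}
for all $v\in H^1(\R^d)$ and all $\Lambda\ge0$ near $\Lambda_0$.
\end{lemma}

\begin{proof}
Let $\Lambda_0>0$. Combining finitely many of the vectors $\be$ by a periodic partition of unity, we obtain a continuous periodic $b$ with
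$$
b(\xi)\cdot j(\xi,V)\ge c\|V\|_{1,\xi}^2-C\|P_\Lambda(\xi)V\|_{-1,\xi}^2
$$
for all $\xi$ and all $\Lambda$ near $\Lambda_0$. Since $|j(\xi,V)|\le C\|V\|_{1,\xi}^2$, we may replace $b$ by a trigonometric polynomial that is uniformly close to it. Integration over $Q$ gives (\ref{mourre-est}).

Let $\Lambda_0=0$. We take $b=(\sin\xi_1,\dots,\sin\xi_d)$, for which $\|b(D)v\|\le\|\nabla v\|$. Fix $\xi\in Q$, $0\le\Lambda\le1$ and $V\in H^1(\Td)$. Put
$$
X=\|\nabla_\xi V\|_{L^2(\Td)},\qquad Y=\|V\|_{L^2(\Td)},\qquad Z=\|P_\Lambda(\xi)V\|_{-1,\xi},\qquad V_1=V-\int_{\Td}V.
$$
By Fourier series, $|\xi|Y\le X$ and $\|V_1\|_{1,\xi}\le CX$. Moreover,
$$
\Big|\int_{\Td}A\nabla_\xi V\cdot\overline{\nabla_\xi V}-\Lambda\int_{\Td}\rho|V|^2\Big|\le Z(X+Y).
$$
Multiplying this inequality first by $\Lambda$ and then by $|\xi|$, we get
\begin{equation}\label{low}
\Lambda Y\le C(\sqrt\Lambda X+Z),\qquad|\xi|X^2\le CX(\sqrt\Lambda X+Z).
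\end{equation}
Now $\xi\cdot j(\xi,V)=\Re\int A\nabla_\xi V\cdot\overline{i\xi\otimes V}$, and $i\xi\otimes V=\nabla_\xi V-\nabla_\xi V_1+i\xi\otimes V_1$. The contribution of $\nabla_\xi V_1$ is at most $|\langle P_\Lambda(\xi)V+\Lambda\rho V,V_1\rangle|\le CX(Z+\Lambda Y)$. That of $i\xi\otimes V_1$ is at most $C|\xi|X^2$. Finally, $|(b-\xi)\cdot j|\le C|\xi|^3XY\le C|\xi|X^2$. In view of (\ref{low}),
$$
b(\xi)\cdot j(\xi,V)\ge\mu X^2-CX(\sqrt\Lambda X+Z).
$$
For small $\Lambda$ the right side is at least $\frac\mu2X^2-CZ^2$, and we integrate over $Q$.
\end{proof}

\section{The exceptional energies}

In this section we prove Theorem \ref{discrete}.

\begin{lemma}\label{thresholds}
The set $\cT\cap[0,K]$ is finite for every $K$.
\end{lemma}

\begin{proof}
By the compactness of $Q\times[0,K]$, it is enough to consider the pairs $(\xi,\Lambda)$ with $0\in\cV(\xi,\Lambda)$ in a small compact neighborhood of a point $(\xi_0,\Lambda_0)$, where $\Lambda_0\ge0$ and $\xi_0\in F_{\Lambda_0}$. For such a pair, (\ref{feynman}) gives unit vectors $c_i\in\ker(H(\xi)-\Lambda)$ and weights $t_i\ge0$, with sum one, such that $\sum t_ic_i^*\nabla H(\xi)c_i=0$. The matrix $S=(\sum t_ic_ic_i^*)^{1/2}$ then satisfies
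$$
\tr(S^*S)=1,\qquad H(\xi)S=\Lambda S,\qquad\tr\big(S^*\nabla H(\xi)S\big)=0.
$$
Thus $(\xi,S)$ is a critical point, with critical value $\Lambda$, of the function $\tr(S^*H(\xi)S)$ on the product of a neighborhood of $\xi_0$ and the sphere $\tr(S^*S)=1$. This function is real analytic. A real analytic function takes only finitely many values on the critical points in a compact set \cite{SS}.
\end{proof}

\begin{lemma}\label{below}
If $0\le K<\inf\cT$, then $F_K$ contains no line.
\end{lemma}

\begin{proof}
Let $\beta(\xi)$ be the lowest eigenvalue of $\rho^{-1}P_0(\xi)$. It is continuous and periodic, and $\beta(\xi)\ge\mu^2\dist(\xi,2\pi\Z^d)^2$. So the connected subsets of $\{\beta\le\mu^2\}$ are bounded. Since $F_K\subset\{\beta\le K\}$, we may assume that $K>\mu^2$.

Lemma \ref{local-positivity} and a partition of unity give a smooth periodic vector field $b$ such that $b(\xi)\cdot j(\xi,V)\ge\mu$ whenever $\mu^2\le\beta(\xi)\le K$, $V\in\cK(\xi,\beta(\xi))$ and $\int\rho|V|^2=1$. Use $V$ as a trial function at nearby points. It follows that the upper right derivative of $\beta$ along the flow of $-b$ is at most $-2\mu$ wherever $\mu^2\le\beta\le K$. Hence, at time $K/\mu$, the flow maps $\{\beta\le K\}$ into $\{\beta\le\mu^2\}$. This map is continuous and moves points by a bounded distance. It would take a line to an unbounded connected set, which is impossible.
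\end{proof}

The next lemma uses the complex quasimomenta of Thomas \cite{Thomas} and, in the plane, periodic isothermal coordinates as in \cite{KL}.

\begin{lemma}\label{thomas}
In cases {\rm(a)} and {\rm(b)} of Theorem \ref{discrete}, no Fermi surface contains a line.
\end{lemma}

\begin{proof}
Let $A=aI$ with $a\in W^{2,\infty}$. If $P_\Lambda(\zeta)V=0$, then $W=\sqrt aV$ solves $-\nabla_\zeta\cdot\nabla_\zeta W+qW=0$, where $q=a^{-1/2}\Delta a^{1/2}-\Lambda\rho/a$ is bounded. By Fourier series, $P_\Lambda(\zeta)$ is therefore injective if
\begin{equation}\label{symbol}
\inf_g|(\zeta+g)\cdot(\zeta+g)|>\|q\|_\infty,
\end{equation}
where $g$ runs over the dual lattice $2\pi\Z^d$.

Suppose that $F_\Lambda$ contains a line. The closure of this line in $\R^d/2\pi\Z^d$ is a coset of a subtorus of positive dimension. So $F_\Lambda$ contains a line $\xi+\R k$ with $k\in\Z^d\setminus\{0\}$, and we may choose $\xi$ on it so that $k\cdot\xi=\pi$. For $\zeta=\xi+itk$ and $t>0$,
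$$
|\Im\,(\zeta+g)\cdot(\zeta+g)|=2t|\pi+k\cdot g|\ge2\pi t.
$$
Thus (\ref{symbol}) holds for large $t$, which contradicts (\ref{fredholm}). This proves case (a).

In case (b), the metric $A^{-1}$ on $\mathbb T^2$ is conformally equivalent to a flat one. Hence there is a smooth diffeomorphism $\Phi$ of $\R^2$, with $\Phi(y+k)=\Phi(y)+Bk$ for an invertible matrix $B$, that transforms $A$ into a smooth multiple of $I$ and $\rho$ into another bounded density. The Fermi surfaces change by a linear map. So the criterion (\ref{symbol}) applies, with $g$ in the lattice dual to $B\Z^2$. Let $n$ be a unit vector and $\zeta=\xi+zn$. If on the right we regard $\xi$, $g$ and $n$ as complex numbers, then
$$
|(\zeta+g)\cdot(\zeta+g)|=|\xi+g+zn|\,|\xi+g+\bar zn|.
$$
In any unit square of the $z$-plane, the points where one of the factors is less than $c$ for some $g$ have area at most $Cc^2$. For small $c$, every unit square thus contains a point where both factors are at least $c$ for all $g$. One of the two factors is always at least $|\Im z|$. So (\ref{symbol}) holds for some $z$, and by (\ref{fredholm}) the line $\xi+\R n$ is not contained in $F_\Lambda$.
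\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{discrete}]
The normals of $\Omega$ form a compact set of nonzero vectors, so $\cR$ is closed by (\ref{closed}). The three lemmas now give everything except case (c). In that case a line parallel to a normal is dense in $\R^d/2\pi\Z^d$. If $\Lambda\in\cR$, then $F_\Lambda=\R^d$, and $\Lambda>0$ by Lemma \ref{below}. Choose $\xi_0$ at which $\dim\cK(\xi_0,\Lambda)$ is smallest. Then $H(\xi)=\Lambda I$ near $\xi_0$, and (\ref{feynman}) shows that $\cV(\xi_0,\Lambda)=\{0\}$. Hence $\cR\subset\cT$.
\end{proof}

\section{Estimates in a boundary layer}

The goal of this section is the following estimate. Note that the norm of $P_\Lambda v$ is taken over $\R^d$, so it includes the boundary term $G$ in (\ref{jump}).

\begin{thm}\label{layer}
Let $\Omega$ be admissible, let $J\subset[0,\infty)\setminus\cR$ be compact, and let $M\ge1$. Then
\begin{equation}\label{layer-est}
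\|v\|_{H^1(\Sigma_M)}\le C\Big\{\|P_\Lambda v\|_{H^{-1}(\R^d)}+R^{-2}\|v\|_{H^1}\Big\}
\end{equation}
for all $R\ge1$, $\Lambda\in J$ and $v\in H^1_0(\Omega_R)$.
\end{thm}

We begin with a half-space.

\begin{lemma}\label{half-space}
Let $J\subset[0,\infty)$ and $\mathcal P\subset\R^d\setminus\{0\}$ be compact. Suppose that no $F_\Lambda$ with $\Lambda\in J$ contains a line parallel to a vector in $\mathcal P$. Let $\Lambda\in J$, and let $\ell$ be a real affine function with $\nabla\ell\in\mathcal P$. If $v\in H^1$ and $f_0,f_1\in L^2$ have compact support in $\{\ell\ge0\}$, and $P_\Lambda v=f_0+\dv f_1$ in $\R^d$, then
\begin{equation}\label{half-est}
\big\|e^{-2\ell}(|v|+|\nabla v|)\big\|\le C\big\|e^{-\ell}(|f_0|+|f_1|)\big\|,
\end{equation}
where $C$ depends only on $A$, $\rho$, $J$ and $\mathcal P$.
\end{lemma}

\begin{proof}
Let $(\xi,p,\Lambda)\in Q\times\mathcal P\times J$. By hypothesis, $P_\Lambda(\xi+zp)$ is injective for some real $z$. By (\ref{fredholm}) it is invertible at every point of some circle $|z+2i|=s$ with $0<s<1$. The same circle works for nearby parameters, with a uniform bound for the inverse. By compactness there are finitely many such circles $\mathcal C_1,\dots,\mathcal C_n$ and a constant $C$ with this property: for every $(\xi,p,\Lambda)\in Q\times\mathcal P\times J$, at least one of the circles satisfies
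\begin{equation}\label{circle}
\sup_{z\in\mathcal C_k}\|P_\Lambda(\xi+zp)^{-1}\|_{H^{-1}(\Td)\to H^1(\Td)}\le C.
\end{equation}

Take $p=\nabla\ell$. Let $V(\xi,z)$, $F_0(\xi,z)$ and $F_1(\xi,z)$ be the Bloch transforms at $\xi$ of $e^{-iz\ell}v$, $e^{-iz\ell}f_0$ and $e^{-iz\ell}f_1$. They are entire in $z$, and
$$
P_\Lambda(\xi+zp)V(\xi,z)=F_0(\xi,z)+\nabla_{\xi+zp}\cdot F_1(\xi,z).
$$
The mean value property on a circle satisfying (\ref{circle}) gives
$$
\|V(\xi,-2i)\|_{H^1(\Td)}^2\le C\sum_{k=1}^n\int_{\mathcal C_k}\Big\{\|F_0(\xi,z)\|_{L^2(\Td)}^2+\|F_1(\xi,z)\|_{L^2(\Td)}^2\Big\}|dz|.
$$
We integrate over $\xi\in Q$ and use Parseval's identity to obtain
$$
\|e^{-2\ell}v\|_{H^1}^2\le C\sum_{k=1}^n\int_{\mathcal C_k}\big\|e^{(\Im z)\ell}(|f_0|+|f_1|)\big\|^2|dz|.
$$
On the circles $\Im z<-1$, and on the supports $\ell\ge0$. This yields (\ref{half-est}).
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{layer}]
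The distribution $P_\Lambda v$ is supported in $\overline{\Omega_R}$. Using a cutoff function, we may write $P_\Lambda v=f_0+\dv f_1$, where $f_0$ and $f_1$ are supported within distance one of $\Omega_R$ and $\|f_0\|+\|f_1\|\le C\|P_\Lambda v\|_{H^{-1}}$.

Fix one of the defining functions $\psi=\psi_i$. By (\ref{closed}) and compactness there is $c_0>0$ such that
$$
\mathcal P=\{\nabla\psi(x):\ x\in\overline\Omega,\ \psi(x)\le c_0\}
$$
satisfies the hypothesis of Lemma \ref{half-space}. So does $\kappa\mathcal P$ for each $\kappa>0$. Put
$$
\Psi(x)=R\psi(x/R),\qquad r=R^{\gamma/(1+\gamma)},\qquad I(\kappa)=\big\|e^{-\kappa\Psi}(|v|+|\nabla v|)\big\|.
$$
Note that $\Psi\ge0$ on $\overline{\Omega_R}$ and $\Psi\ge-C$ on the supports of $f_0$ and $f_1$. We claim that
\begin{equation}\label{recursion}
I(2\kappa)\le C_\kappa\big\{\|P_\Lambda v\|_{H^{-1}}+r^{-1}I(\kappa)\big\}\qquad\text{for every }\kappa>0.
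\end{equation}

Let $y$ run over a maximal $r$-separated subset of $\overline{\Omega_R}$. Choose $\chi_y\in C_0^\infty(B(y,2r))$ with $0\le\chi_y\le1$, $|\nabla\chi_y|\le C/r$ and $\sum\chi_y=1$ on $\overline{\Omega_R}$. The balls have bounded overlap, and
\begin{equation}\label{localized}
P_\Lambda(\chi_yv)=\chi_yf_0-\nabla\chi_y\cdot(f_1+A\nabla v)+\dv\big(\chi_yf_1-A(\nabla\chi_y\otimes v)\big).
\end{equation}
On $B(y,2r)$ we have
$$
|\Psi(x)-\Psi(y)-\nabla\Psi(y)\cdot(x-y)|\le CR^{-\gamma}r^{1+\gamma}=C.
$$
Thus, for a large constant $C_0$, the affine function $\ell_y(x)=\Psi(y)+\nabla\Psi(y)\cdot(x-y)+C_0$ is nonnegative on the supports of all the terms in (\ref{localized}), and $|\ell_y-\Psi|\le C$ on the ball. If $\psi(y/R)\le c_0$, Lemma \ref{half-space} with $\ell=\kappa\ell_y$ gives
$$
\big\|e^{-2\kappa\Psi}(|\chi_yv|+|\nabla(\chi_yv)|)\big\|
\le C_\kappa\Big\||f_0|+|f_1|+r^{-1}e^{-\kappa\Psi}(|v|+|\nabla v|)\Big\|_{L^2(B(y,2r))}.
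$$
If $\psi(y/R)>c_0$, then $\Psi\ge c_0R-Cr$ on the ball. So $e^{-\kappa\Psi}\le C_\kappa r^{-1}$ there, and the same inequality is immediate. Squaring and summing over $y$ proves (\ref{recursion}).

Choose an integer $n$ with $n\gamma/(1+\gamma)\ge2$, and apply (\ref{recursion}) with $\kappa=2^{-1},\dots,2^{-n}$. Since $I(2^{-n})\le C\|v\|_{H^1}$, we get
$$
I(1)\le C\big\{\|P_\Lambda v\|_{H^{-1}}+R^{-2}\|v\|_{H^1}\big\}.
$$
At the points of $\Omega_R$ within distance $M$ of $R\Gamma_i$ we have $\Psi\le CM$. As $\partial\Omega=\bigcup\Gamma_i$, summation over $i$ gives (\ref{layer-est}).
\end{proof}

\section{Rellich estimates}

Throughout this section $\Omega$ is admissible and $J\subset[0,\infty)\setminus\cE$ is compact.

\begin{thm}\label{rellich}
Let $R\ge1$, $\Lambda\in J$ and $v\in H^1_0(\Omega_R)$. Suppose that $P_\Lambda v=f+G$ in $\R^d$, where $f\in L^2$ and $G\in H^{-1}$ is supported in $\overline{\Sigma_1}$. Then
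\begin{equation}\label{rellich-est}
\|\nabla v\|^2+\Lambda\|v\|^2\le C\big\{R^2\|f\|^2+R\|G\|_{H^{-1}}^2\big\}.
\end{equation}
\end{thm}

The following identity takes the place of the Rellich identity.

\begin{lemma}\label{virial}
Let $b:\R^d\to\R^d$ be a trigonometric polynomial and $\cM=\frac i2\big(x_\ell b_\ell(D)+b_\ell(D)x_\ell\big)$. For every $v\in H^1$ with compact support and every real $\Lambda$,
\begin{equation}\label{virial-id}
\Re\langle P_\Lambda v,\cM v\rangle=\int_Qb(\xi)\cdot j(\xi,\widehat v(\xi))\,d\xi.
\end{equation}
\end{lemma}

\begin{proof}
The operator $\cM$ is skew-symmetric and commutes with $\rho$, so $\Re\langle\rho v,\cM v\rangle=0$. Put $S_\ell=ib_\ell(D)$ and let $e_\ell$ be the coordinate vectors. Since $S_\ell$ is skew-adjoint and commutes with $A$ and $\nabla$,
$$
\begin{aligned}
2\fa(v,\cM v)&=\fa(v,x_\ell S_\ell v)-\fa(S_\ell v,x_\ell v)\\
&=\int x_\ell\big\{A\nabla v\cdot\overline{\nabla S_\ell v}-A\nabla S_\ell v\cdot\overline{\nabla v}\big\}+2\int A\nabla v\cdot\overline{e_\ell\otimes S_\ell v}.
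\end{aligned}
$$
The first integral is purely imaginary, by the symmetry of $A$. By Parseval's identity, the real part of the last integral is the right side of (\ref{virial-id}).
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{rellich}]
By compactness we may assume that $\Lambda$ is near a fixed $\Lambda_0\in J$. Take $b$ and $N=N(v)$ from Lemma \ref{mourre}. Both $b_\ell(D)$ and $[b_\ell(D),x_\ell]$ are finite combinations of translations. Hence, for some $M\ge2$ depending on $b$,
$$
\|\cM v\|\le CR\|b(D)v\|+C\|v\|\le CRN,\qquad\|\cM v\|_{H^1(\Sigma_2)}\le CR\|v\|_{H^1(\Sigma_M)}.
$$
From (\ref{mourre-est}), (\ref{virial-id}) and (\ref{locality}) we obtain
\begin{equation}\label{rellich-1}
N^2\le C\big\{R\|f\|N+R\|G\|_{H^{-1}}\|v\|_{H^1(\Sigma_M)}+\|f\|^2+\|G\|_{H^{-1}}^2\big\}.
\end{equation}
Since $\Lambda\int\rho|v|^2=\fa(v,v)-\langle f+G,v\rangle$, we may add $\Lambda\|v\|^2$ to the left side. By Theorem \ref{layer} and Poincar\'e's inequality,
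\begin{equation}\label{rellich-2}
\|v\|_{H^1(\Sigma_M)}\le C\big\{\|f\|+\|G\|_{H^{-1}}+R^{-1}\|\nabla v\|\big\}.
\end{equation}
We insert this in (\ref{rellich-1}) and use the Cauchy inequality to get (\ref{rellich-est}).
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{cauchy}]
We prove (\ref{cauchy-R}) for large $R$. Let $P_\Lambda u=f$ in $\Omega_R$ and $g=\partial u/\partial\nu$. We may assume that
$$
B=\|g\|_{L^2(\partial\Omega_R)}+\|u\|_{L^2(\partial\Omega_R)}+\|f\|
$$
is finite. For a small $s>0$ put $z=(1-s^{-1}\dist(x,\partial\Omega_R))_+u$ and $v=u-z\in H^1_0(\Omega_R)$. Then $P_\Lambda v=f+G$ in $\R^d$, where
$$
\langle G,\varphi\rangle=\int_{\partial\Omega_R}g\cdot\overline\varphi\,d\sigma-\int_{\Omega_R}\big(A\nabla z\cdot\overline{\nabla\varphi}-\Lambda\rho z\cdot\overline\varphi\big).
$$
So $G$ is supported in $\overline{\Sigma_1}$ and $\|G\|_{H^{-1}}\le C(B+\|z\|_{H^1(\Omega_R)})$. By (\ref{rellich-2}),
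\begin{equation}\label{cauchy-1}
\|u\|_{H^1(\Omega_R\cap\Sigma_1)}\le C\big\{B+\|z\|_{H^1(\Omega_R)}+R^{-1}\|\nabla v\|\big\}.
\end{equation}
Here and below $C$ is independent of $s$. Integration along segments transversal to the boundary gives
\begin{equation}\label{cauchy-2}
\|z\|_{H^1(\Omega_R)}\le C\|\nabla u\|_{L^2(\Omega_R\cap\Sigma_{Cs})}+Cs^{-1/2}B.
\end{equation}

There is $p>2$ such that, for $y\in\partial\Omega_R$,
$$
\|\nabla u\|_{L^p(\Omega_R\cap B(y,1/2))}\le C\big\{\|u\|_{H^1(\Omega_R\cap B(y,1))}+\|f\|_{L^2(B(y,1))}+\|g\|_{L^2(\partial\Omega_R\cap B(y,1))}\big\}.
$$
This is Meyers' estimate \cite{Meyers,Giaquinta}. Indeed, a bi-Lipschitz flattening and an even reflection reduce it to the interior case, and $f$, $\Lambda\rho u$ and $g\,d\sigma$ belong locally to $W^{-1,p}$ when $p$ is close to $2$. By H\"older's inequality and a covering of the boundary,
\begin{equation}\label{cauchy-3}
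\|\nabla u\|_{L^2(\Omega_R\cap\Sigma_{Cs})}\le Cs^{\frac12-\frac1p}\big\{\|u\|_{H^1(\Omega_R\cap\Sigma_1)}+B\big\}.
\end{equation}
We combine (\ref{cauchy-1})--(\ref{cauchy-3}) and fix $s$ so small that the norm of $z$ on the right can be absorbed. This gives
$$
\|z\|_{H^1(\Omega_R)}+\|G\|_{H^{-1}}\le C\{B+R^{-1}\|\nabla v\|\}.
$$
Theorem \ref{rellich} now yields $\|\nabla v\|^2+\Lambda\|v\|^2\le C\{R^2\|f\|^2+RB^2+R^{-1}\|\nabla v\|^2\}$. The last term is absorbed for large $R$. Since $u=v+z$, (\ref{cauchy-R}) follows.
\end{proof}

\section{Observability in a narrow window}

Let $\phi_k$ be the Dirichlet eigenfunctions in $\Omega_R$, chosen real and orthonormal in $L^2(\rho\,dx)$, and let $\omega_k^2$ be their eigenvalues, with $\omega_k>0$. If a solution $u$ of the rescaled problem (\ref{wave}) is a finite combination of the $\phi_k$, then
\begin{equation}\label{wave-G}
\rho\,\partial_t^2u+\cL u=G\ \text{ in }\R^d\times\R,\qquad G(t)=\frac{\partial u}{\partial\nu}(t)\,d\sigma.
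\end{equation}
Fix $0<t_1<t_2<T$ and $\chi\in C_0^\infty(0,T)$ with $0\le\chi\le1$ and $\chi=1$ on $[t_1,t_2]$. Put $\chi_R(t)=\chi(t/R)$ and
$$
\mathcal O(u)=\int_\R\chi_R(t)^2\|G(t)\|_{H^{-1}}^2\,dt.
$$
By (\ref{jump}), $\mathcal O(u)$ is bounded by the right side of the rescaled inequality (\ref{obs}).

\begin{thm}\label{window}
Let $\Omega$ be admissible, $\omega_0>0$ and $\Lambda_0=\omega_0^2\notin\cE$. Suppose that $t_2-t_1>T_*(\{\Lambda_0\})$. Then there are $\eta,C>0$ such that $E(u)\le C\mathcal O(u)$ for all large $R$ and all solutions of the form
\begin{equation}\label{narrow}
u(t)=\sum_{|\omega_k-\omega_0|\le\eta}c_ke^{-i\omega_kt}\phi_k.
\end{equation}
\end{thm}

We normalize $\sum|c_k|^2=1$. We always take $\eta<\min(1,\omega_0/2)$ so small that $\omega^2\notin\cR$ for $|\omega-\omega_0|\le2\eta$. In this section $C$ is independent of $\eta$, while $C_\eta$ may depend on it. For every $t$ we have $\int\rho|u|^2=1$ and
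\begin{equation}\label{narrow-est}
E(u)+\|u\|_{H^1}\le C,\qquad\|\partial_tu+i\omega_0u\|\le C\eta,\qquad\|P_{\Lambda_0}u\|_{H^{-1}}\le C\eta+\|G\|_{H^{-1}}.
\end{equation}

\begin{lemma}\label{time-layer}
For every $M\ge1$,
\begin{equation}\label{time-layer-est}
\int_{Rt_1}^{Rt_2}\|u(t)\|_{H^1(\Sigma_M)}^2\,dt\le C_{\eta,M}\big\{\mathcal O(u)+R^{-1}\big\}.
\end{equation}
\end{lemma}

\begin{proof}
The function $U=\chi_Ru$ solves $\rho\,\partial_t^2U+\cL U=\chi_RG+f$, where $f=\rho(2\chi_R'\partial_tu+\chi_R''u)$. By (\ref{narrow-est}), $\int\|f\|^2dt\le C/R$ and $\int\|U\|_{H^1}^2dt\le CR$. Write $\widetilde U(\omega)=\int e^{i\omega t}U(t)\,dt$. Then
$$
P_{\omega^2}\widetilde U(\omega)=\widetilde{\chi_RG}(\omega)+\widetilde f(\omega).
$$
Theorem \ref{layer} and Plancherel's theorem give
$$
\int_{|\omega-\omega_0|\le2\eta}\|\widetilde U(\omega)\|_{H^1(\Sigma_M)}^2\,d\omega\le C_{\eta,M}\big\{\mathcal O(u)+R^{-1}\big\}.
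$$
For the other frequencies we use $\widetilde U(\omega)=\sum c_k\widetilde{\chi_R}(\omega-\omega_k)\phi_k$ and orthogonality:
$$
\int_{|\omega-\omega_0|>2\eta}\|\widetilde U(\omega)\|_{H^1}^2\,d\omega\le C\int_{|s|>\eta}|\widetilde{\chi_R}(s)|^2\,ds\le\frac C{\eta^2}\int|\chi_R'|^2\,dt\le\frac C{\eta^2R}.
$$
A second use of Plancherel's theorem finishes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{window}]
We split $u$ into finitely many pieces, each of which travels in a definite direction.

\emph{Step One: the decomposition.} Let $\xi_0\in F_{\Lambda_0}$. The compact convex sets $(t_2-t_1)\cV(\xi_0,\Lambda_0)$ and $\mathcal D$ are disjoint, and $0\in\mathcal D$. So there is $\be\in\R^d$ with
\begin{equation}\label{separation}
\be\cdot\bv>1\ \text{ for }\bv\in\cV(\xi_0,\Lambda_0),\qquad\max_{x\in\overline\Omega}\be\cdot x-t_2<\min_{x\in\overline\Omega}\be\cdot x-t_1.
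\end{equation}
If $\xi_0\notin F_{\Lambda_0}$, then (\ref{separation}) holds with $\be=0$. By Lemma \ref{local-positivity} and compactness, there are finitely many real continuous periodic functions $p_i(\xi)$ with $\sum p_i^2=1$, and vectors $\be_i$ satisfying the second inequality in (\ref{separation}), such that (\ref{positivity}) holds on the support of $p_i$ with $\be=\be_i$ and $\Lambda=\Lambda_0$. These choices do not depend on $\eta$. Choose real trigonometric polynomials $q_i$ with $|q_i-p_i|\le\eta$, and put $w_i=q_i(D)u$. By (\ref{wave-G}),
\begin{equation}\label{wave-w}
\rho\,\partial_t^2w_i+\cL w_i=q_i(D)G.
\end{equation}
Define the density $\varrho(w)=-\rho\Im(\partial_tw\cdot\overline w)$. It follows from (\ref{narrow-est}) that
\begin{equation}\label{charge}
\int\big|\varrho(w_i)-\omega_0\rho|w_i|^2\big|\,dx\le C\eta,\qquad\sum_i\int\varrho(w_i)\,dx\ge\omega_0-C\eta.
\end{equation}

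\emph{Step Two: a conservation law.} Fix $i$ and drop it from the notation. Choose a real $\theta\in C_0^\infty(\R)$ with $\int\theta^2=1$, supported strictly between the two sides of the second inequality in (\ref{separation}). Put
$$
\varphi(x,t)=\theta\Big(\frac{\be\cdot x-t}R\Big),\qquad\Phi(x,t)=\int_{-\infty}^{(\be\cdot x-t)/R}\theta(s)^2\,ds.
$$
The support of $w$ lies within a distance $C_\eta$ of $\Omega_R$. For large $R$ we therefore have $\Phi(\cdot,Rt_1)=1$ and $\Phi(\cdot,Rt_2)=0$ on this support. Pair (\ref{wave-w}) with $\Phi w$ and take imaginary parts. Since $\Im\fa(w,\Phi w)=\int\nabla\Phi\cdot\bj(w)$, we obtain
\begin{equation}\label{conservation}
\frac d{dt}\int\Phi\,\varrho(w)\,dx=\frac1R\int\varphi^2\big\{\be\cdot\bj(w)-\varrho(w)\big\}dx-\Im\big\langle G,q(D)(\Phi w)\big\rangle.
\end{equation}
The operator $q(D)$ involves only finitely many translations. By (\ref{locality}) there is $M=M(\eta)$ such that
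\begin{equation}\label{boundary-term}
\big|\big\langle G,q(D)(\Phi w)\big\rangle\big|\le C_\eta\|G\|_{H^{-1}}\|u\|_{H^1(\Sigma_M)}.
\end{equation}

\emph{Step Three: the interior term.} Consider the bounded Hermitian form
$$
\mathcal B(v)=\int\big\{\be\cdot\bj(v)-\omega_0\rho|v|^2\big\}dx
$$
on $H^1(\R^d)$. Since $\varphi$ is real, $\varphi^2\bj(w)=\bj(\varphi w)$. By (\ref{charge}), the integral on the right of (\ref{conservation}) is at least $\mathcal B(\varphi w)-C\eta$. The functions $\varphi w$ and $p(D)(\varphi u)$ are bounded in $H^1$ by $C$. The first and second derivatives of $\varphi$ are $O(R^{-1})$, so
$$
\|\varphi w-p(D)(\varphi u)\|_{H^1}\le\|[\varphi,q(D)]u\|_{H^1}+\eta\|\varphi u\|_{H^1}\le C_\eta R^{-1}+C\eta.
$$
On the other hand, (\ref{positivity}), (\ref{parseval}) and (\ref{narrow-est}) give
$$
\mathcal B\big(p(D)(\varphi u)\big)\ge-C\|P_{\Lambda_0}(\varphi u)\|_{H^{-1}}^2\ge-C\big\{\eta^2+R^{-2}+\|G\|_{H^{-1}}^2\big\}.
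$$
Therefore
\begin{equation}\label{interior-term}
\int\varphi^2\big\{\be\cdot\bj(w)-\varrho(w)\big\}dx\ge-C\eta-C_\eta R^{-1}-C\|G\|_{H^{-1}}^2.
\end{equation}

We integrate (\ref{conservation}) over $[Rt_1,Rt_2]$. By (\ref{boundary-term}), (\ref{interior-term}) and Lemma \ref{time-layer},
$$
\int\varrho(w_i)(x,Rt_1)\,dx\le C\eta+C_\eta\big\{\mathcal O(u)+R^{-1}\big\}.
$$
Summing over $i$ and using (\ref{charge}), we get $\omega_0\le C\eta+C_\eta\{\mathcal O(u)+R^{-1}\}$. We first fix $\eta$ small and then take $R$ large. This gives $\mathcal O(u)\ge c>0$, which proves the theorem because $E(u)\le C$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{sharp}}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Let $u$ be a solution with values in $\cH(J)$, let $E=E(u)$, and let $G$ be as in (\ref{wave-G}). Since $J$ is bounded, $\|G(t)\|_{H^{-1}}^2\le CE$ for all $t$.

Suppose first that $0\notin J$. We saw after Lemma \ref{local-positivity} that $T_*(J)<\infty$. Given $T>T_*(J)$, choose $t_1$ and $t_2$ in Section 6 with $t_2-t_1>T_*(J)$. Theorem \ref{window} provides an interval around each point of $\sqrt J$. By complex conjugation it also provides one around each point of $-\sqrt J$. Choose finitely many functions $\zeta_l\in C_0^\infty(\R)$, each supported in one of these intervals, with $\sum\zeta_l=1$ on $\pm\sqrt J$. Put $u_l=\zeta_l(i\partial_t)u$. For large $R$,
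$$
E\le C\sum_lE(u_l)\le C\sum_l\mathcal O(u_l).
$$
The boundary term of $u_l$ is the convolution in time $K_l*G$, where $K_l$ is a Schwartz function. We have
$$
\chi_R(K_l*G)(t)-K_l*(\chi_RG)(t)=\int K_l(s)\{\chi_R(t)-\chi_R(t-s)\}G(t-s)\,ds.
$$
Since $\|\chi_R-\chi_R(\cdot-s)\|_{L^2(\R)}\le C|s|R^{-1/2}$, the right side has norm at most $C(E/R)^{1/2}$ in $L^2(\R;H^{-1})$. Hence $\mathcal O(u_l)\le C\mathcal O(u)+CE/R$. For large $R$ we conclude that $E\le C\mathcal O(u)$, which implies (\ref{obs}).

For a general $J$ we pass from Theorem \ref{rellich} to the wave equation by the method of Burq and Zworski \cite{BZ} and Miller \cite{Miller}. We claim that, for all $\omega\in\R$ and $v\in\cH(J)$,
\begin{equation}\label{hautus}
\|\nabla v\|^2+\omega^2\|v\|^2\le CR^2\|P_{\omega^2}v\|_{L^2(\Omega_R)}^2+CR\Big\|\frac{\partial v}{\partial\nu}\Big\|_{L^2(\partial\Omega_R)}^2.
\end{equation}
Since $\cE$ is closed, $J$ has a compact neighborhood $J'$ in $[0,\infty)$ that avoids $\cE$. For $\omega^2\in J'$, (\ref{hautus}) follows from Theorem \ref{rellich} and (\ref{jump}). For $\omega^2\notin J'$ it follows from the eigenfunction expansion, which gives $\|P_{\omega^2}v\|_{L^2(\Omega_R)}\ge c(1+\omega^2)\|v\|$ and $\|\nabla v\|\le C\|v\|$.

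Let $T\ge1$ and $U(t)=\chi_0(t/(RT))u(t)$, where $\chi_0\in C_0^\infty(0,1)$ is fixed and not identically zero. Since $\|u(t)\|^2\le CR^2E$,
$$
\int\big(\|\nabla U\|^2+\|\partial_tU\|^2\big)dt\ge cRTE-\frac{CRE}T,\qquad
\int\|\rho\,\partial_t^2U+\cL U\|_{L^2(\Omega_R)}^2dt\le\frac{CE}{RT}.
$$
We apply (\ref{hautus}) to $\widetilde U(\omega)$, integrate in $\omega$ and divide by $R$. The result is
$$
cTE\le\frac{CE}T+C\int_0^{RT}\!\!\int_{\partial\Omega_R}\Big|\frac{\partial u}{\partial\nu}\Big|^2d\sigma\,dt,
$$
with $c$ and $C$ independent of $T$. This proves (\ref{obs}) for large $T$.
\end{proof}

For the converse we need an upper bound for the conormal derivative. We use the $L^2$ Dirichlet estimate of Kenig and Shen \cite[Theorem 1.1]{KS2}; see \cite[Chapter 8]{Shen} for $d=2$ and for disconnected boundaries. It says that if $A$ is H\"older continuous, $\cL z=0$ in $\Omega_R$ and $z=\varphi$ on $\partial\Omega_R$, then the nontangential maximal function of $z$ has $L^2(\partial\Omega_R)$ norm at most $C\|\varphi\|_{L^2(\partial\Omega_R)}$.

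\begin{lemma}\label{small-scale}
Let $A$ be H\"older continuous and $R$ large. If $v\in H^1_0(\Omega_R)$ and $\cL v=f\in L^2$ in $\Omega_R$, then
$$
\Big\|\frac{\partial v}{\partial\nu}\Big\|_{L^2(\partial\Omega_R)}\le C\big\{\|v\|_{H^1(\Sigma_1)}+\|f\|_{L^2(\Sigma_1)}\big\}.
$$
\end{lemma}

\begin{proof}
Let $\varphi$ be Lipschitz on $\partial\Omega_R$, and let $z\in H^1(\Omega_R)$ be the solution above. Choose a cutoff function $\zeta$, supported in $\Sigma_1$ and equal to one on $\Sigma_{1/2}$, with $|\nabla\zeta|\le C$. The maximal function estimate and Caccioppoli's inequality give
$$
\|z\|_{L^2(\Omega_R\cap\Sigma_2)}+\big\||\nabla\zeta|\,\nabla z\big\|_{L^2(\Omega_R)}\le C\|\varphi\|_{L^2(\partial\Omega_R)}.
$$
Since $\fa(\zeta v,z)=0$,
$$
\Big\langle\frac{\partial v}{\partial\nu},\varphi\Big\rangle
=\int_{\Omega_R}\Big\{A\nabla v\cdot\overline{\nabla\zeta\otimes z}-A(\nabla\zeta\otimes v)\cdot\overline{\nabla z}-\zeta f\cdot\overline z\Big\}.
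$$
The lemma follows by duality.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{sharp}]
As in the classical proofs that geometric control is necessary (see \cite{Ralston,BLR}), we construct a wave packet that stays away from the boundary. Packets of Bloch waves are well known; see for instance \cite{APR}.

Near $\xi_0$ there are real analytic $\omega(\xi)>0$ and $V(\xi)\in\cK(\xi,\omega(\xi)^2)$ with $\int\rho|V|^2=1$, $\omega(\xi_0)^2=\Lambda$ and $\nabla\omega(\xi_0)=\bv$. Fix a nonzero $g\in C_0^\infty(\R^d)$ and put $h=R^{-3/4}$. For large $R$ the function
$$
W(x,t)=h^{-d/2}\int g\Big(\frac{\xi-\xi_0}h\Big)e^{i\xi\cdot(x-Rx_0)-i\omega(\xi)t}\,V(\xi)(x)\,d\xi
$$
solves $\rho\,\partial_t^2W+\cL W=0$ in $\R^d\times\R$. By Parseval's identity, $\|W(t)\|\approx1$ and $\|P_\Lambda W(t)\|\le Ch$.

Let $0\le t\le RT$ and substitute $\xi=\xi_0+h\eta$. The function $t\{\omega(\xi)-\omega(\xi_0)-h\bv\cdot\eta\}$ has all its derivatives in $\eta$ bounded on the support of $g$, because $Rh^2\le1$. Integration by parts in $\eta$ therefore gives, for all $k\in\Z^d$ and all $n$,
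$$
\|W(t)\|_{H^1(k+(0,1)^d)}\le C_nh^{d/2}\big(1+h|k-Rx_0-t\bv|\big)^{-n}.
$$
Choose $\zeta\in C_0^\infty(\Omega)$ equal to one near the segment $[x_0,x_0+T\bv]$, and put $w=\zeta(x/R)W$. Since $hR=R^{1/4}$, it follows that
\begin{equation}\label{packet}
\|w\|\approx1,\qquad\|P_\Lambda w\|_{H^{-1}}\le Ch,\qquad\|\rho\,\partial_t^2w+\cL w\|_{H^{-1}}\le C_nR^{-n}\ \text{ for all }n.
\end{equation}

Write $w=\sum w_k\phi_k$, and let $\Pi$ be the spectral projection onto $\cH(J)$. The second estimate in (\ref{packet}) implies $\sum(1+\omega_k^2)^{-1}(\omega_k^2-\Lambda)^2|w_k|^2\le Ch^2$. Since $\Lambda$ is an interior point of the bounded set $J$,
$$
\|w-\Pi w\|_{H^1}+\|P_\Lambda\Pi w\|_{L^2(\Omega_R)}\le Ch.
$$
Let $u$ be the solution in $\Omega_R$ with initial data $(\Pi w(0),\Pi\partial_tw(0))$. By Duhamel's formula and the last estimate in (\ref{packet}), $\|u-\Pi w\|\le C_nR^{-n}$ for all $n$. On $\cH(J)$ the $L^2$ norm of a function controls its $H^1$ norm and the $L^2(\Omega_R)$ norm of its image under $\cL$. Hence
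$$
\|u-w\|_{H^1}+\|P_\Lambda u\|_{L^2(\Omega_R)}\le Ch\qquad\text{for }0\le t\le RT.
$$
In particular, $E(u)\ge\fa(u,u)\ge\Lambda\int\rho|u|^2-Ch\ge c$. But $w=0$ on $\Sigma_1$, so Lemma \ref{small-scale} gives
$$
\int_0^{RT}\!\!\int_{\partial\Omega_R}\Big|\frac{\partial u}{\partial\nu}\Big|^2d\sigma\,dt\le CRh^2=CR^{-1/2}.
$$
Thus (\ref{obs}) fails as $R\to\infty$.

It remains to prove the last assertion. The case $T>T_*(J)$ is Theorem \ref{main}. Let $T<T_*(J)$. Then there are $t>T$ and a point $\xi_0$ on a simple band with $\omega(\xi_0)^2\in J$ and $t\nabla\omega(\xi_0)\in\mathcal D$. The set $\mathcal D$ is the closure of the open convex set $\Omega-\Omega$, which contains $0$. So $T\nabla\omega(\xi_0)\in\Omega-\Omega$. Since $J$ avoids $\cT$, we have $\nabla\omega(\xi_0)\ne0$. After a small change of $\xi_0$ we may therefore assume that $\omega(\xi_0)^2$ is interior to $J$. By convexity $\Omega$ contains a segment $[x_0,x_0+T\nabla\omega(\xi_0)]$, and the first part applies.
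\end{proof}

\end{document}
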